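\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{lemA}{Lemma A}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Lipschitz gradients and stresses of $a$-harmonic mappings]
{Lipschitz gradients and stresses of $a$-harmonic mappings with nearly quadratic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

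\begin{document}

\begin{abstract}
We study the system $\dv(a(|Du|)Du)=0$ for mappings from $\R^n$ to $\R^N$, when the ellipticity constants of $a$ are close to $1$ in terms of $n$ alone. We prove that the Hessian is locally bounded if $a$ is nonincreasing, and that the stress $a(|Du|)Du$ is locally Lipschitz if $a$ is nondecreasing. No homogeneity or strict monotonicity of $a$ is assumed.

For $p$ near $2$ this proves, in all dimensions $n$ and $N$, the $C^1$-threshold conjecture of Behn, Diening and Nowak and the vectorial $C^{p'}$-conjecture. For $p<2$ the optimal H\"older exponent of the Hessian of $p$-harmonic mappings, over all $N$, is found to be $\frac{2}{n+2}(2-p)+o(2-p)$.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this work is to find out how smooth $a$-harmonic functions and mappings are at their critical points, in any dimension. On surfaces, Adamowicz and Veronelli~\cite{av} showed that $a^{\kappa}(|\nabla u|)\nabla u\in W^{1,2}_{loc}$ for $0\le\kappa\le1$. From this they derived a complex representation of the gradient, a description of the critical set, and convexity properties of the length of level curves. In higher dimensions there is no such representation and little is known about the critical set. We show that, for nearly quadratic growth and suitable $\kappa$, the same fields are nevertheless Lipschitz, even for systems.

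Let us describe the setting. Let $a\in C^1(0,\infty)$ be positive and satisfy
\begin{equation}\tag{A}\label{A}
 0<\alpha\le 1+\frac{sa'(s)}{a(s)}\le\beta\qquad\hbox{for all }s>0 .
\end{equation}
We write
\[
 \ep:=\max\{|1-\alpha|,|\beta-1|\},\qquad f(t):=-\log a(e^t),
\]
so that $|f'|\le\ep$. In order to have Schauder estimates away from the critical set, we use the customary condition
\begin{equation}\tag{H}\label{H}
 |f'(t)-f'(t')|\le c_H|t-t'|^{\gamma}\qquad\hbox{for all }t,t'\in\R,
\end{equation}
with some $c_H>0$ and $\gamma\in(0,1]$. It is not needed for our estimate at critical points, Proposition~\ref{prop-crit}.

Let $\Om\subset\R^n$ be open, $n\ge2$, and set $\Phi(s):=\int_0^s ta(t)\,dt$. A mapping $u\in W^{1,1}_{loc}(\Om,\R^N)$ with $\Phi(|Du|)\in L^1_{loc}(\Om)$ is \emph{$a$-harmonic} if it locally minimizes $\int\Phi(|Du|)$ or, equivalently, if it is a weak solution of
\begin{equation}\label{eq}
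 \dv\big(a(|Du|)Du\big)=0 .
\end{equation}
Here and below $|\cdot|$ is the Frobenius norm.

\begin{ex}[The $p$-harmonic system]
For $a(s)=s^{p-2}$ we have $f'\equiv2-p$ and $\ep=|p-2|$.
\end{ex}

\begin{ex}[Nonhomogeneous systems]
The function $a(s)=(b^2+s^2)^{(p-2)/2}$ is monotone and satisfies \eqref{A} and \eqref{H} uniformly in $b$, with $\ep=|p-2|$. More generally, any bounded Lipschitz function $f'$ of one sign with $\sup|f'|<1$ defines a monotone $a$ satisfying both conditions. It may vanish on arbitrarily long intervals, so $a$ need not be comparable to a power.
\end{ex}

The gradient of an $a$-harmonic mapping is H\"older continuous, by the work of Uhlenbeck~\cite{uh} and of Diening, Stroffolini and Verde~\cite{dsv}. Behn, Diening and Nowak~\cite[Conjecture 1.1]{bdn} conjectured much more for $p$-harmonic mappings: for all $n$ and $N$,
\[
 Du\in C^1\quad\hbox{if }1<p\le2,\qquad\qquad |Du|^{p-2}Du\in C^1\quad\hbox{if }p\ge2 .
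\]
This is the \emph{$C^1$-threshold conjecture}. Its companion is the \emph{$C^{p'}$-conjecture}, see~\cite{atu} and~\cite[Conjecture 1.4]{bdn}. It says that for $p>2$ the solutions of the $p$-Poisson system with bounded right-hand side are locally $C^{1,1/(p-1)}$.

For scalar functions in the plane these statements are theorems of Iwaniec and Manfredi~\cite{im} and of Ara\'ujo, Teixeira and Urbano~\cite{atu}, respectively. For scalar functions in higher dimensions, Lee and Lee~\cite{ll} treated $p>2$ near $2$, see also~\cite{near2}, and the $C^{p'}$-conjecture is now known for all $p>2$, see Lee and Oh~\cite{lo}. The paper~\cite{bdn} proves the $C^1$-threshold conjecture on explicit intervals of exponents for scalar functions with $n=3,4$ and for planar systems. To the best of our knowledge, for systems with $n\ge3$ neither conjecture has been proved in the literature for any $p\ne2$.

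Our first result concerns general functions $a$. Note that $a$ is nonincreasing precisely when one can take $\beta=1$, which is the case of logarithmic convexity in~\cite[Theorem 1.1]{av}.

\begin{theorem}[Lipschitz regularity]\label{thm1}
Let $n\ge2$ and $\kappa\in[0,\frac{2}{n+2})\cup(\frac45,1]$. There is $\ep_*=\ep_*(n,\kappa)>0$ with the following property. Suppose that $a$ satisfies \eqref{A} with $\ep\le\ep_*$, as well as \eqref{H}, and that
\begin{equation}\tag{M}\label{M}
 a\hbox{ is nonincreasing if }\kappa<\tfrac{2}{n+2},\qquad a\hbox{ is nondecreasing if }\kappa>\tfrac45 .
\end{equation}
Then, for every $N\ge1$ and every $a$-harmonic $u:\Om\to\R^N$, the field $Z:=a^{\kappa}(|Du|)Du$ is locally Lipschitz. For concentric balls $B_R\subset B_{2R}\Subset\Om$ it holds that
\begin{equation}\label{est-main}
 \|DZ\|_{L^\infty(B_R)}\le\frac CR\,\|Z\|_{L^\infty(B_{2R})},\qquad C=C(n,N,\kappa,c_H,\gamma).
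\end{equation}
In particular, $u\in C^{1,1}_{loc}$ for nonincreasing $a$ $(\kappa=0)$, and the stress is locally Lipschitz for nondecreasing $a$ $(\kappa=1)$.
\end{theorem}

For powers, the freedom in the choice of $\kappa$ gives our second result.

\begin{theorem}[The $p$-harmonic system]\label{thm2}
Let $n\ge2$ and $0<\kappa<\frac2{n+2}$. There is $\ep_*=\ep_*(n,\kappa)>0$ such that the following holds for all $N\ge1$.
\begin{itemize}
\item[(i)] If $2-\ep_*<p<2$, then every $p$-harmonic mapping $u:\Om\to\R^N$ belongs to $C^{2,\sigma}_{loc}$, where $\sigma=\frac{\kappa(2-p)}{1-\kappa(2-p)}$.
\item[(ii)] If $2<p<2+\ep_*$, then $|Du|^{p-2}Du\in C^{1,\sigma}_{loc}$ for every $p$-harmonic mapping, with some $\sigma=\sigma(p)>0$. Moreover, if $w\in W^{1,p}_{loc}(\Om,\R^N)$ and $\dv(|Dw|^{p-2}Dw)\in L^\infty(\Om,\R^N)$, then $w\in C^{1,1/(p-1)}_{loc}$.
\end{itemize}
\end{theorem}

\begin{rem}
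The constant $\frac2{n+2}$ cannot be increased in either theorem. Consider
\[
 u(x)=|x|^{d-2}\Big(x\otimes x-\tfrac1n|x|^2\,{\rm Id}\Big),\qquad\hbox{where}\quad d\big(d+n-2+(p-2)(d-1)\big)=2n,\quad d>1;
\]
cf.~\cite{bbds} for examples of this kind. Since $|Du|$ is a multiple of $|x|^{d-1}$, separation of variables shows that $u$ is $p$-harmonic. Its degree is $d=2+\frac2{n+2}(2-p)+O((2-p)^2)$. If $\kappa>\frac2{n+2}$ and $p<2$ is close to $2$, then $Z$ is homogeneous of degree less than one and $u$ is not in the class $C^{2,\sigma}$ of (i). We do not claim that $\frac45$ is optimal.
\end{rem}

Near a critical point we follow, from scale to scale, the projection $P$ of the solution onto harmonic quadratic mappings. This device comes from free boundary problems, see Andersson, Shahgholian and Weiss~\cite{asw}. Perturbing harmonic quadratics in $p$ is also the idea behind the scalar results in~\cite{acp,ll}. To first order, $P$ changes at a rate $I(P)$ given by an explicit integral. In {\bf Section 2} we prove that $\frac2{n+2}\le I(P)\le\frac45$ for every target dimension, and we deduce both theorems from a decay estimate at critical points.

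That estimate is proved in {\bf Section 3}. For nonhomogeneous $a$ there need not be any gain at a single scale. We therefore introduce a bounded corrector and show that the errors, summed over all scales, are at most a constant plus a small multiple of the total change of $\log a$. {\bf Appendix A} contains a preliminary estimate of Cordes type.

Let us state the limits of these results. They are perturbative: $\ep_*$ depends on $n$ and we do not compute it. Thus the two conjectures are settled here only near $p=2$. The metric is Euclidean throughout, and we do not address unique continuation, which~\cite{av} obtains on surfaces.

\section{Harmonic quadratic mappings and the proofs of the main results}

Let $\Sp$ be the unit sphere of $\R^n$. Denote by $\cQ$ the space of mappings $P:\R^n\to\R^N$ with components $P^\mu(x)=\frac12x\cdot H^\mu x$, where each $H^\mu$ is symmetric and traceless. We equip it with the product $\langle P,h\rangle:=\fint_\Sp P\cdot h$ and the corresponding norm. For $P\neq0$ let
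\begin{equation}\label{def-I}
 I(P):=\frac1{(n+2)\|P\|^2}\fint_\Sp\sum_\mu P^\mu\,\nabla P^\mu\cdot\nabla\log|DP| .
\end{equation}

\begin{lem}\label{lem-I}
For every $N\geq 1$ and every nonzero $P\in\cQ$ we have $\frac2{n+2}\le I(P)\le\frac45$.
\end{lem}

\begin{proof}
Let $S:=\sum_\mu(H^\mu)^2$. Then $|DP|^2=x\cdot Sx=:Q$ and $\|P\|^2=\tr S/(2n(n+2))$. After scaling and rotating, we may assume that $S$ is diagonal, with eigenvalues $\lambda_i$ of sum $1$. Set $m_{ij}:=\sum_\mu(H^\mu_{ij})^2$, so that
\begin{equation}\label{rows}
 \sum_jm_{ij}=\lambda_i .
\end{equation}
If $\lambda_i=0$, the $i$-th row of each $H^\mu$ vanishes, and we omit $i$ from all sums.

Let $\EE$ denote the standard Gaussian mean on $\R^n$. By homogeneity,
\[
 I(P)=\sum_\mu\EE\,\frac{(x\cdot H^\mu x)(x\cdot SH^\mu x)}{Q}.
\]
Let $h^\mu\in\R^n$ be the diagonal of $H^\mu$. Since $Q$ is even in each variable,
\begin{equation}\label{split}
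 I(P)=\sum_\mu K(h^\mu)+\sum_{i\ne j}m_{ij}k_{ij},
\end{equation}
where
\[
 k_{ij}:=(\lambda_i+\lambda_j)\,\EE\,\frac{x_i^2x_j^2}Q,\qquad K(h):=\EE\Big[\bar h\sum_ih_ix_i^2\Big],\qquad \bar h:=\sum_i\pi_ih_i,\qquad\pi_i:=\frac{\lambda_ix_i^2}Q .
\]

\emph{The lower bound.} Let $h$ be one of the $h^\mu$, so $\sum h_i=0$. Since $x_i\partial_i\bar h=2\pi_i(h_i-\bar h)$, Gaussian integration by parts gives
\[
 K(h)=\sum_ih_i\,\EE[x_i\partial_i\bar h]=2\fint_\Sp{\rm Var}_\pi(h).
\]
Here the variance is taken with respect to the probability vector $\pi=\pi(x)$. For $z_i:=Qh_i/\lambda_i$ we find
\begin{align*}
 \fint_\Sp{\rm Cov}_\pi(h,z)&=\fint_\Sp\sum_ix_i^2h_i(h_i-\bar h)=\frac{|h|^2-K(h)}n,\\
 \fint_\Sp{\rm Var}_\pi(z)&=\fint_\Sp\Big[Q\sum_i\frac{h_i^2x_i^2}{\lambda_i}-\Big(\sum_ih_ix_i^2\Big)^2\Big]=\frac1{n(n+2)}\sum_i\frac{h_i^2}{\lambda_i}.
\end{align*}
Therefore the inequality ${\rm Var}_\pi(h-z)\ge0$ yields
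\begin{equation}\label{low1}
 (n+4)K(h)\ge4|h|^2-\frac2{n+2}\sum_i\frac{h_i^2}{\lambda_i}.
\end{equation}

Now let $i\ne j$ and $\varrho:=\lambda_i+\lambda_j$. We have
\[
 k_{ij}=n\varrho\fint_\Sp\frac{x_i^2x_j^2}{Q},\qquad\fint_\Sp x_i^2x_j^2=\frac1{n(n+2)},\qquad\fint_\Sp x_i^2x_j^2\,Q=\frac{1+2\varrho}{n(n+2)(n+4)} .
\]
The Cauchy--Schwarz inequality, followed by $b^2/y\ge4b-4y$ for $y>0$, gives
\begin{equation}\label{low2}
 (n+4)k_{ij}\ge\frac{(n+4)^2}{(n+2)(2+1/\varrho)}\ge4-\frac4{(n+2)\varrho}\ge4-\frac1{n+2}\Big(\frac1{\lambda_i}+\frac1{\lambda_j}\Big).
\end{equation}
Inserting \eqref{low1} and \eqref{low2} into \eqref{split} and using \eqref{rows}, we obtain
\[
 (n+4)I(P)\ge4-\frac2{n+2}\sum_{i,j}\frac{m_{ij}}{\lambda_i}\ge4-\frac{2n}{n+2}=\frac{2(n+4)}{n+2}.
\]

\emph{The upper bound.} Write $1/Q=\frac12\int_0^\infty e^{-tQ/2}dt$, and set $q_i:=(1+t\lambda_i)^{-1}$ and $J:=\prod_iq_i^{1/2}$. Computing the Gaussian moments and using $\sum q_ih_i=-t\sum\lambda_iq_ih_i$, we get
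\[
 K(h)=\int_0^\infty J\Big[\sum_i\lambda_iq_i^2h_i^2-\frac t2\Big(\sum_i\lambda_iq_ih_i\Big)^2\Big]dt\le\sum_ih_i^2\int_0^\infty\lambda_iq_i^{5/2}dt=\frac23|h|^2 .
\]
Similarly, $k_{ij}=\frac\varrho2\int_0^\infty Jq_iq_j\,dt$. The integrand is at most $(q_iq_j)^{3/2}$, and also at most $(1+t\varrho)^{-3/2}(1+t(1-\varrho))^{-1/2}$. Integration of these two bounds gives
\[
 k_{ij}\le\min\Big\{\frac{\lambda_i+\lambda_j}{(\sqrt{\lambda_i}+\sqrt{\lambda_j})^2},\ \frac{\sqrt\varrho}{\sqrt\varrho+\sqrt{1-\varrho}}\Big\}\le1 .
\]
Suppose that all the eigenvalues are at most $\frac45$. If $\varrho\le\frac9{10}$, then $k_{ij}\le\frac34$. Otherwise $\lambda_i,\lambda_j\in[\frac1{10},\frac45]$ and $k_{ij}\le\frac58$. Hence $I(P)\le\frac34$ by \eqref{split}. If instead $\lambda_1>\frac45$, say, then $\sum_{i\ne j}m_{ij}\le2(1-\lambda_1)<\frac25$ by \eqref{rows}. In that case $I(P)\le\frac25+\frac35\cdot\frac23=\frac45$.
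\end{proof}

Lemma~\ref{lem-I} is the algebraic input for Proposition~\ref{prop-crit} below. We first show how the main results follow from that proposition. Throughout, we set
\[
 \psi(s):=s\,a^\kappa(s),\qquad\hbox{so that}\qquad|Z|=\psi(|Du|).
\]
We always assume $\ep\le\frac14$. Then $\psi$ is increasing and $\psi(ts)\le t^2\psi(s)$ for $t\ge1$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma A the field $Z$ is continuous, and it vanishes on the critical set. Let $x\in B_R$ with $Du(x)\neq0$. Proposition~\ref{prop-crit}, applied in $B_R(x)$, provides a radius $\rho$ and a matrix $c\ne0$ such that
\begin{equation}\label{rho}
 |Du-c|\le\tfrac12|c|\quad\hbox{in }B_\rho(x),\qquad\frac{|Z(x)|}\rho\le\frac CR\|Z\|_{L^\infty(B_{2R})} .
\end{equation}
Rescale so that $\rho=|c|=a(|c|)=1$; this preserves \eqref{A} and \eqref{H}. The values of $Du$ then lie in a convex set at distance $\frac12$ from the origin. Hence the difference quotients of $u$ solve linear, uniformly strongly elliptic systems in divergence form. By Lemma A and \eqref{H}, the coefficients are uniformly H\"older continuous in a smaller ball. The Schauder estimates, see~\cite[Chapter III]{gi}, show that $u$ is $C^2$ near $x$ and, after scaling back, that
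\[
 |D^2u(x)|\le C|Du(x)|/\rho .
\]
Thus $|DZ(x)|\le C|Z(x)|/\rho$, and \eqref{rho} gives the bound \eqref{est-main} on the open set $\{Z\ne0\}$. A continuous field on a ball whose derivative is bounded off its zero set is Lipschitz with the same bound. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
In case (i) we use Theorem~\ref{thm1} with the given $\kappa$ and put $X:=Du$. In case (ii) we use it with $\kappa=\frac9{10}$ and put $X:=|Du|^{p-2}Du$. In both cases $|Z|=|Du|^m$ with $m:=1+\kappa(p-2)$, and $X=|Z|^\sigma Z$. Here $1+\sigma=1/m$ in (i) and $1+\sigma=(p-1)/m$ in (ii), so $0<\sigma<1$.

Fix a ball $B_R$ with $B_{2R}\Subset\Om$; in this paragraph the constants may depend on $u$ and on the ball. Since $a$ is smooth, the preceding proof also gives $|D^3u(x)|\le C|Du(x)|/\rho^2$. As $1/\rho\le C/|Z(x)|$ by \eqref{rho}, we get
\[
 |DX|\le C|Z|^\sigma,\qquad|D^2X|\le C|Z|^{\sigma-1}\qquad\hbox{on }B_R\cap\{Z\ne0\}.
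\]
At the zeros of $Z$ the field $X$ is differentiable with $DX=0$, because $Z$ is Lipschitz, say with constant $L_0$. Let $x,y\in B_R$ with $|Z(x)|\ge|Z(y)|$. If $|Z(x)|\le2L_0|x-y|$, the first bound gives $|DX(x)-DX(y)|\le C|x-y|^\sigma$. Otherwise $|Z|\ge|Z(x)|/2$ on the segment $[x,y]$, and the second bound gives the same conclusion. Hence $X\in C^{1,\sigma}_{loc}$.

Finally, let $p>2$. The map $Z\mapsto|Z|^{1/m-1}Z=Du$ is $\frac1m$-H\"older. So \eqref{est-main} and Lemma A give
\[
 R^{1/m}[Du]_{C^{0,1/m}(B_R)}\le C\|Du\|_{L^\infty(B_{2R})}\le C\Big(\fint_{B_{4R}}|Du|^p\Big)^{1/p}
\]
whenever $B_{4R}\Subset\Om$, with $C$ independent of $u$ and with $\frac1m>\frac1{p-1}$. By~\cite[Proposition 5.1]{bdn}, a uniform interior $C^{1,\nu}$ estimate for $p$-harmonic mappings with some $\nu>\frac1{p-1}$ implies the $C^{1,1/(p-1)}_{loc}$ regularity of solutions with bounded right-hand side. This is the last assertion.
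\end{proof}

\section{Critical points of $a$-harmonic mappings}

The following proposition shows that $\psi(|Du|)$ grows at most linearly with the distance to the critical set. Unless stated otherwise, constants in this section depend on $n$ only.

\begin{prop}\label{prop-crit}
Let $n$ and $\kappa$ be as in Theorem~\ref{thm1}. There are $\ep_*,C>0$, depending only on $n$ and $\kappa$, with the following property. Let $a$ satisfy \eqref{A} with $\ep\le\ep_*$, and \eqref{M}. Let $u$ be $a$-harmonic near $\overline B_R(x)$, with $|Du|\le G$ on this ball and $Du(x)\ne0$. Then there are $\rho\in(0,R/2]$ and a matrix $c\neq0$ such that
\[
 |Du-c|\le\tfrac12|c|\quad\hbox{in }B_\rho(x),\qquad\frac{\psi(|Du(x)|)}\rho\le C\,\frac{\psi(G)}R .
\]
\end{prop}

We take $x=0$ and $R=1$. For $0<r\le1$, let $c(r)+DP(r)$ be the orthogonal projection of $Du$ in $L^2(B_r)$ onto the sum of the constant matrices and the gradients of elements of $\cQ$. These two subspaces are orthogonal. By Green's formula, the mappings $x\mapsto c(r)x$ and $P(r)\in\cQ$ are the spherical harmonic components of degree one and two of $u|_{\partial B_r}$. Define the excess
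\[
 E(r):=\frac1r\Big(\fint_{B_r}|Du-c(r)-DP(r)|^2\Big)^{1/2}.
\]
By Lemma A there is $\Lambda=\Lambda(n)\ge1$ such that
\begin{equation}\label{osc}
 |Du-c(r)|\le\tfrac12\Lambda\,r\big(\|P(r)\|+E(r)\big)\qquad\hbox{in }B_{r/2}.
\end{equation}

We measure the strength of the nonlinearity at gradients of size $e^\tau$ by
\[
 \eta(\tau):=\int_\R|f'(t)|\,e^{-|t-\tau|/2}\,dt .
\]
Note that $\eta\le4\ep$ and $\eta(\tau')\le e^{|\tau-\tau'|/2}\eta(\tau)$.

\subsection{The corrector}

For a continuous matrix field $F$ on $\overline B_1$ and a polynomial mapping $h$, let
\[
 \cT(F,h):=\fint_\Sp(Fx)\cdot h-\frac1n\fint_{B_1}F:Dh .
\]
If moreover $F\in W^{1,1}$, this equals $\frac1n\fint_{B_1}h\cdot\dv F$. For $P\in\cQ$ and a continuous function $\phi$ of polynomial growth on $\R$, put
\[
 \cM_P(\phi):=\cT\big(\phi(\log|DP|)\,DP,\ P\big).
\]
Since $P$ is harmonic, \eqref{def-I} gives, for $P\neq0$,
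\begin{equation}\label{moments}
 \cM_P(1)=0,\qquad\cM_P(y\mapsto y)=I(P)\|P\|^2 .
\end{equation}
The corrector is defined by
\[
 W(P,\tau):=\cM_P(\phi_\tau),\qquad\phi_\tau(y):=\int_0^y\big(f(\tau+t)-f(\tau)\big)\,dt .
\]

\begin{lem}\label{lem-W}
On $\{\|P\|\le1\}\times\R$ the function $W$ is bounded by $C\ep$ and is Lipschitz with constant $C\ep$. Moreover, for $P\ne0$,
\begin{equation}\label{dW}
 \cM_P\big(f(\tau+\cdot)\big)=\partial_\tau W(P,\tau)+I(P)\|P\|^2f'(\tau).
\end{equation}
\end{lem}

\begin{proof}
We have $\partial_\tau\phi_\tau(y)=f(\tau+y)-f(\tau)-yf'(\tau)$, so \eqref{dW} follows from \eqref{moments}. Furthermore,
\[
 |\phi_\tau(y)|\le\ep y^2,\qquad|\partial_y\phi_\tau(y)|+|\partial_\tau\phi_\tau(y)|\le3\ep|y| .
\]
Since $P=\frac12(DP)x$, the two integrands defining $W$ are $\frac12|\xi x|^2\phi_\tau(\log|\xi|)$ and $|\xi|^2\phi_\tau(\log|\xi|)$, evaluated at $\xi=DP(x)$. For bounded $\xi$ they are bounded by $C\ep$ and are $C\ep$-Lipschitz in $(\xi,\tau)$. It remains to note that $|Dh|\le C\|h\|$ on $\overline B_1$ for all $h\in\cQ$.
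\end{proof}

\subsection{Passing to a smaller scale}

\begin{lem}\label{lem-step}
There are $\theta=e^{-L}\in(0,\frac14]$ and $C$, depending only on $n$, such that the following holds if $\ep\le\ep_0$, with $\ep_0$ as in Lemma A. Let $Y>0$ and $\tau:=\log(rY)$, and define
\[
 c:=\frac{c(r)}{rY},\quad P:=\frac{P(r)}Y,\quad E:=\frac{E(r)}Y,\qquad c':=\frac{c(\theta r)}{rY},\quad P':=\frac{P(\theta r)}Y,\quad E':=\frac{E(\theta r)}Y .
\]
If $\|P\|+E\le2$ and $|c|\le2\Lambda$, then
\begin{equation}\label{crude}
 |c'-c|+\|P'-P\|\le C\eta(\tau),\qquad E'\le\tfrac12E+C\eta(\tau).
\end{equation}
If in addition $\|P\|\ge\frac12$, then
\begin{equation}\label{fine}
 \Big|\langle P-P',P\rangle-\int_{\tau-L}^\tau\cM_P\big(f(t+\cdot)\big)\,dt\Big|\le C\ep\big(\eta(\tau)+E+|c|\big).
\end{equation}
\end{lem}

\begin{proof}
Replace $u$ by $u(r\,\cdot)/(r^2Y)$ and $a$ by $a(e^\tau\cdot)/a(e^\tau)$. As $\cM_P(1)=0$, we may thus assume that $r=Y=1$, $\tau=0$ and $f(0)=0$. Write $\eta=\eta(0)$. The system becomes
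\[
 \Delta u=\dv F,\qquad F:=\mathcal F(Du),\qquad\mathcal F(\xi):=\big(1-e^{-f(\log|\xi|)}\big)\xi .
\]
Let $\mathcal F_0(\xi):=f(\log|\xi|)\,\xi$. From $|f(y)|\le\min\{\ep|y|,\eta e^{|y|/2}\}$ and $\ep\le\frac14$ we get
\begin{equation}\label{F1}
 |\mathcal F(\xi)|\le\eta(1+|\xi|^2),\qquad|\mathcal F(\xi)-\mathcal F_0(\xi)|\le C\ep\eta(1+|\xi|^2).
\end{equation}
Next, $\mathcal F_0(\xi)-\mathcal F_0(\zeta)=f(\log|\zeta|)(\xi-\zeta)+\big(f(\log|\xi|)-f(\log|\zeta|)\big)\xi$. The inequality $t|\log t|\le|t-1|(1+\log^+t)$, with $t=|\xi|/|\zeta|$, therefore gives
\begin{equation}\label{F2}
 |\mathcal F_0(\xi)-\mathcal F_0(\zeta)|\le\ep|\xi-\zeta|\big(1+2\big|\log|\zeta|\big|+\log^+|\xi|\big).
\end{equation}

Let $h$ be a harmonic polynomial mapping, homogeneous of degree $d\in\{1,2\}$. The field $Du-F$ is continuous and divergence free. Test it with $h$ on $B_t$ and use $\int_{B_t}Du:Dh=\frac dt\int_{\partial B_t}u\cdot h$. This gives
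\begin{equation}\label{ode}
 \frac{\rm d}{{\rm d}t}\Big(t^{-d}\fint_\Sp u(tx)\cdot h(x)\Big)=t^{-d}\,\cT\big(F(t\,\cdot),h\big).
\end{equation}
The integral of the right-hand side over $[\theta,1]$ is linear in $F$ and is bounded by $C(n,\theta)\|F\|_{L^1(B_1)}\|h\|$. Since $\|Du\|_{L^2(B_1)}\le C$, the first estimate in \eqref{crude} follows from \eqref{F1}.

By \eqref{osc} and \eqref{F1} we have $|F|\le C\eta$ in $B_{1/2}$. So the solution $v\in W^{1,2}_0(B_{1/2})$ of $\Delta v=\dv F$ satisfies $\|Dv\|_{L^2}\le C\eta$. The mapping $u-v-P-cx$ is harmonic in $B_{1/2}$, and the $L^2$ norm of its gradient is at most $C(E+\eta)$. Its second order Taylor polynomial is an affine mapping plus an element of $\cQ$. Hence
\[
 E'\le C\theta(E+\eta)+C\theta^{-1-n/2}\eta ,
\]
with $C$ independent of $\theta$. We fix $\theta\le\frac14$ with $C\theta\le\frac12$, which completes the proof of \eqref{crude}.

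Suppose now that $\|P\|\ge\frac12$. Then $C^{-1}|x\cdot e|\le|DP(x)|\le C$ in $B_1$ for some unit vector $e$, and so $\|\log|DP|\|_{L^2(B_1)}\le C$. Also, $\|Du-DP\|_{L^2(B_1)}\le C(E+|c|)$. By \eqref{F1}, \eqref{F2} and the Cauchy--Schwarz inequality,
\[
 \|F-\mathcal F_0(DP)\|_{L^1(B_1)}\le C\ep(\eta+E+|c|).
\]
Integrate \eqref{ode} over $[\theta,1]$ with $h=P$, and replace $F$ by $\mathcal F_0(DP)$ at the cost of this error. Since $\cT\big(\mathcal F_0(DP(t\,\cdot)),P\big)=t\,\cM_P\big(f(\log t+\cdot)\big)$, we arrive at \eqref{fine}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-crit}]
We shall first choose $\delta\in(0,\frac14]$ small in terms of $n$ and $\kappa$, and then $\ep_*\le\min\{\delta,\ep_0\}$ small in terms of $n$, $\kappa$ and $\delta$. Constants which may depend on $\delta$ are denoted by $C_\delta$. Let $r_k:=\theta^k$, let $c_k,P_k,E_k$ be the values of $c(\cdot),P(\cdot),E(\cdot)$ at $r_k$, and set
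\[
 A_k:=\|P_k\|+E_k,\qquad Y_k:=\|P_k\|+\delta E_k,\qquad s_k:=r_kY_k .
\]
Let $k_*$ be the first index with $|c_k|\ge\Lambda r_kA_k$. It is finite, because $c_k\to Du(0)\ne0$ and $r_kA_k\to0$ by the continuity of $Du$. For $k<k_*$ we have $Y_k>0$, and we define
\[
 \tau_k:=\log s_k,\qquad\eta_k:=\eta(\tau_k),\qquad b_k:=|c_k|/s_k\le\Lambda/\delta,\qquad W_k:=W(P_k/Y_k,\tau_k).
\]

\emph{Claim:} If $k+1<k_*$, then $Y_{k+1}\le2Y_k$, and for some $I_k\in[\frac2{n+2},\frac45]$ it holds that
\begin{equation}\label{claim}
 \log\frac{Y_{k+1}}{Y_k}\le W_{k+1}-W_k-I_k\big(f(\tau_k)-f(\tau_{k+1})\big)+C\delta\eta_k+C\ep b_k .
\end{equation}

\emph{Proof of the claim:} Suppose first that $E_k>\|P_k\|$. We apply \eqref{crude} with $r=r_k$ and $Y=A_k\le2E_k$. Since $\eta\le4\ep$, for small $\ep$ we get
\[
 Y_{k+1}\le Y_k-\tfrac\delta2E_k+C\ep E_k\le\big(1-\tfrac\delta8\big)Y_k .
\]
Thus $y:=\log(Y_k/Y_{k+1})\ge\delta/8$. On the other hand,
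\[
 |W_{k+1}-W_k|+|f(\tau_k)-f(\tau_{k+1})|\le C\ep+\ep(L+y)\le y
\]
for small $\ep$. So \eqref{claim} holds with $I_k=\frac45$.

Suppose now that $E_k\le\|P_k\|$. We use Lemma~\ref{lem-step}, and its notation, with $r=r_k$ and $Y=Y_k$. Then $E\le1$, $\|P\|=1-\delta E$ and $|c|=b_k\le2\Lambda$. By \eqref{crude},
\[
 \|P'\|\le\|P\|-\frac{\langle P-P',P\rangle}{\|P\|}+C\eta_k^2\le\|P\|-\langle P-P',P\rangle+C\delta\eta_k .
\]
Hence $Y':=Y_{k+1}/Y_k=\|P'\|+\delta E'$ satisfies
\begin{equation}\label{Yp}
 Y'-1\le-\tfrac\delta2E-\langle P-P',P\rangle+C\delta\eta_k,\qquad|Y'-1|\le\delta E+C\eta_k\le\tfrac12 .
\end{equation}
By \eqref{fine} and \eqref{dW}, up to an error of at most $C\ep(\eta_k+E+b_k)$, the product $\langle P-P',P\rangle$ equals
\[
 W(P,\tau_k)-W(P,\tau_k-L)+I(P)\|P\|^2\big(f(\tau_k)-f(\tau_k-L)\big).
\]
We have $\tau_{k+1}=\tau_k-L+\log Y'$ and $P_{k+1}/Y_{k+1}=P'/Y'$. So \eqref{crude} and \eqref{Yp} give
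\[
 |\tau_{k+1}-(\tau_k-L)|+\|P_{k+1}/Y_{k+1}-P\|\le C(\eta_k+E).
\]
Both $W$ and $f$ are $C\ep$-Lipschitz, and $0\le1-\|P\|^2\le E$. Consequently, with $I_k:=I(P)$,
\[
 \langle P-P',P\rangle\ge W_k-W_{k+1}+I_k\big(f(\tau_k)-f(\tau_{k+1})\big)-C\ep(\eta_k+E+b_k).
\]
We insert this into \eqref{Yp}, absorb $C\ep E$ into $\frac\delta2E$, and use $\log Y'\le Y'-1$. The bounds on $I_k$ come from Lemma~\ref{lem-I}. The claim is proved.

\smallskip
Next we sum the errors. Suppose that $k_*\ge1$ and let $m:=k_*-1$. By the claim, $s_{k+1}\le s_k/2$ for $k<m$. Therefore
\[
 \sum_{k<m}e^{-|t-\tau_k|/2}\le C\,e^{-{\rm dist}(t,[\tau_m,\tau_0])/2}\qquad\hbox{for all }t\in\R.
\]
Since $f$ is monotone and $|f'|\le\ep$, it follows that
\begin{equation}\label{sum-eta}
 \sum_{k<m}\eta_k\le C\big(1+|V|\big),\qquad V:=f(\tau_0)-f(\tau_m).
\end{equation}
Estimate \eqref{crude} with $Y=A_k\in[Y_k,Y_k/\delta]$ gives $|c_{k+1}-c_k|\le C_\delta\eta_ks_k$. Hence $b_k\le\frac12b_{k+1}+C_\delta\eta_k$ for $k<m$, and so
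\begin{equation}\label{sum-b}
 \sum_{k<m}b_k\le b_m+C_\delta\sum_{k<m}\eta_k\le C_\delta\big(1+|V|\big).
\end{equation}
Summing \eqref{claim} and using \eqref{sum-eta}, \eqref{sum-b} and $|W_k|\le C\ep$, we obtain
\[
 \log\frac{Y_m}{Y_0}\le-\sum_{k<m}I_k\big(f(\tau_k)-f(\tau_{k+1})\big)+(C\delta+C_\delta\ep)|V|+C_\delta .
\]
If $a$ is nonincreasing, all the differences $f(\tau_k)-f(\tau_{k+1})$ are nonnegative, and the first term on the right is at most $-\frac2{n+2}V$. If $a$ is nondecreasing, they are nonpositive, and that term is at most $\frac45|V|$. We now fix $\delta$, and then $\ep_*$, so that $C\delta+C_\delta\ep_*$ does not exceed the distance from $\kappa$ to $[\frac2{n+2},\frac45]$. In both cases $\log(Y_m/Y_0)\le-\kappa V+C_\delta$. Since $e^{V}=a(s_m)/a(s_0)$ and $s_0=Y_0\le CG$, this means that
\begin{equation}\label{final}
 \frac{\psi(s_m)}{r_m}\le C_\delta\,\psi(s_0)\le C_\delta\,\psi(G).
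\end{equation}

Finally, take $\rho:=r_{k_*}/2$ and $c:=c_{k_*}$. By \eqref{osc} and the choice of $k_*$, we have $|Du-c|\le|c|/2$ in $B_\rho$. In particular $c\ne0$, since $Du(0)\ne0$. If $k_*=0$, the second assertion is immediate. Otherwise \eqref{osc} at the radius $r_m$ gives $|Du(0)|\le2\Lambda r_mA_m\le C_\delta s_m$. As $\rho=\theta r_m/2$, the second assertion follows from \eqref{final}.
\end{proof}

\section*{Appendix A}

Here we record the preliminary regularity used above. It is a standard perturbation argument of Cordes type, cf.~\cite{mw,ta} and~\cite[Appendix A]{av}. We include the proof in order to check that the constants depend neither on $N$ nor on \eqref{H}.

\begin{lemA}
There are $\ep_0\in(0,\frac14]$ and $C$, depending only on $n$, with the following property. If $a$ satisfies \eqref{A} with $\ep\le\ep_0$, then every $a$-harmonic $u:\Om\to\R^N$ belongs to $C^{1,1/2}_{loc}$. For each ball $B_r\Subset\Om$ and each constant matrix $c$,
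\begin{equation}\tag{A.1}\label{cordes}
 \sup_{B_{r/2}}|Du-c|+r^{1/2}[Du]_{C^{0,1/2}(B_{r/2})}\le C\Big(\fint_{B_r}|Du-c|^{3/2}\Big)^{2/3}.
\end{equation}
\end{lemA}

\begin{proof}
First let $v\in W^{2,2}_{loc}(B_1,\R^N)$ satisfy $|\Delta v|\le\ep|D^2v|$ almost everywhere. Then $\Delta v=\mathcal B\,D^2v$ for a measurable field $\mathcal B$ of linear maps of norm at most $\ep$, which we extend by zero. By the Calder\'on--Zygmund and Marcinkiewicz--Zygmund theorems, the operator $T=D^2\Delta^{-1}$ is bounded on $L^q(\R^n,\R^N)$ for $\frac32\le q\le2n$, with a bound $C_n$ independent of $N$. If $\ep C_n\le\frac12$, then ${\rm Id}-\mathcal BT$ is inverted on all these spaces by the same Neumann series. For a cutoff function $\varphi$,
\[
 \big|({\rm Id}-\mathcal BT)\Delta(\varphi v)\big|\le C\big(|\nabla\varphi||Dv|+|D^2\varphi||v|\big).
\]
So the $W^{1,q}$ norm of $v$ on a ball controls its $W^{2,q}$ norm on a smaller ball. Starting from $q=\frac32$, finitely many applications of the Sobolev inequality lead to $q=2n$. Since an affine mapping can be subtracted from $v$, the Morrey and Poincar\'e inequalities give \eqref{cordes} for $v$.

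Now let $u$ be $a$-harmonic and let $B\Subset\Om$ be a ball. Choose smooth functions $f_j\to f$ locally uniformly, with $f_j'$ compactly supported and $|f_j'|\le\ep$. Let $a_j$ and $\Phi_j$ be the corresponding functions. Then $\Phi_j\to\Phi$ locally uniformly on $[0,\infty)$, and $\Phi_j(s)/s^{3/2}$ is bounded below on $[1,\infty)$ by a positive constant independent of $j$. Let $u_j$ be mollifications of $u$. By Jensen's inequality, after passing to a subsequence of the $f_j$ we have
\[
 \limsup_j\int_B\Phi_j(|Du_j|)\le\int_B\Phi(|Du|).
\]
Let $v_j$ minimize $\int_B\Phi_j(|Dv|)$ with the boundary values of $u_j$. This integrand is smooth and uniformly convex, with bounded Hessian. Hence $v_j\in W^{2,2}_{loc}(B)$, and expanding the system gives $|\Delta v_j|\le\ep|D^2v_j|$.

The $v_j$ are bounded in $W^{1,3/2}(B)$. By the first part, a subsequence converges weakly in $W^{1,3/2}(B)$ and in $C^1_{loc}(B)$ to a mapping $v$ with the boundary values of $u$. Fatou's lemma gives $\int_B\Phi(|Dv|)\le\int_B\Phi(|Du|)$, and so $v=u$ by strict convexity. Passing to the limit in \eqref{cordes} on balls $B_r\Subset B$ completes the proof.
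\end{proof}

\end{document}
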